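\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

\begin{document}

\title{On the complexity of sampling with stochastic gradients\\ from dependent data streams}
\author{Claude}
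\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We ask how much of a stationary data stream must be read in order to sample from $\pi\propto\rme^{-U}$ on $\R^d$, when each observation yields one unbiased estimate of $\nabla U$. Let $\nabla U$ be $L$-Lipschitz, let $\pi$ satisfy a log-Sobolev inequality with constant $a$, and let the gradient noise have norm at most $R$ and variance at most $\sigma^2$ in every direction. We construct a sampler that uses $(L+\sigma^2+R\sqrt L)/a$ stochastic gradients, taken one mixing time apart, up to a factor that is subpolynomial in the dimension, the inverse accuracy and the other parameters. The best earlier high-accuracy bound, for independent data, is $(L\sqrt d+R^2)/a$. For $\sigma^2\ge L$ we prove that the new rate is optimal, already for independent data. For well-conditioned targets we also determine, up to the same factor, the optimal rate under a $p$-th moment condition for every $p\geq2$, and the optimal dependence on the mixing time.
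\end{abstract}

\section{Introduction}

Consider the task of drawing one sample from
\[
\pi(\rmd\theta)\propto\rme^{-U(\theta)}\,\rmd\theta,\qquad\theta\in\R^d,
\]
when the gradient $h:=\nabla U$ cannot be evaluated. What is available instead is a strictly stationary data stream $(X_n)_{n\ge0}$ and a measurable function $H$ with
\[
h(\theta)=\E[H(\theta,X_0)],\qquad\theta\in\R^d .
\]
The usual method is stochastic gradient Langevin dynamics (SGLD) \cite{WT},
\begin{equation}\label{sgld}
\theta_{n+1}=\theta_n-\lambda H(\theta_n,X_{n+1})+\sqrt{2\lambda}\,\xi_{n+1}.
\end{equation}
Barkhagen, Chau, Moulines, R\'asonyi, Sabanis and Zhang \cite{BCMRSZ} showed that it does not need independent data. For strongly convex $U$ and conditionally $L$-mixing streams, it reaches Wasserstein accuracy $\epsilon$ after $\epsilon^{-2-o(1)}$ observations. See \cite{CMRSZ} for non-convex $U$, and \cite{DK,PW} for other analyses of \eqref{sgld}.

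These results concern one recursion. Behind them is the question of how many observations \emph{any} method needs. With exact gradients there is now a good answer. A number of queries subpolynomial in $d$ suffices \cite{OAI,GYH}, and a polylogarithmic number does not \cite{ZS}. With stochastic gradients, even independent ones, the optimal rate has been known only in fixed dimension \cite{OW}. In high dimension the best high-accuracy bound that we know of is $\tilde O((L\sqrt d+R^2)/a)$, in the notation of the abstract \cite{CCDR}.

We show that for bounded noise the right quantity is
\begin{equation}\label{rate}
\frac{L+\sigma^2+R\sqrt L}{a},
\end{equation}
up to subpolynomial factors. For dependent data the observations are taken one mixing time apart. The dimension is absent from \eqref{rate}, and the size $R$ of the noise enters linearly. Suppose for instance that $L$, $a$ and $\sigma$ are of order one. Then locating the mode of $\pi$ to within distance one can take $R^2$ observations, whereas about $R$ observations give a sample of any inverse-polynomial accuracy.

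The upper bound has two ingredients. The first is an explicit rule that turns a minibatch with unknown noise distribution into an almost exactly Gaussian vector with the same mean. The second is a sampler of subpolynomial cost that works with Gaussian gradient noise of variance $L$ in every coordinate.

Section \ref{sec:mix} introduces the measure of dependence that we use. Section \ref{sec:main} contains the assumptions, the results and a comparison with the literature. The upper bounds are proved in Section \ref{sec:up} and the lower bounds in Section \ref{sec:low}. Two analytic estimates are left to Appendices \ref{app:A} and \ref{app:B}.

\paragraph{Notations and conventions.}
We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor, $\|\cdot\|_{\rm op}$ for the operator norm, and $\|Y\|_p$ for the $L^p$ norm of $\|Y\|$. Total variation distance, relative entropy and quadratic Wasserstein distance are $\TV$, $\KL$ and $W_2$. The letters $\xi,Z,G$ stand for standard Gaussian vectors, and $\varphi$ for their density. A \emph{method reading $n$ observations} chooses, for $j=1,\dots,n$, a point $\vartheta_j$ from its own randomness and the earlier answers, receives $H(\vartheta_j,X_j)$, and then outputs a point $\hat\theta$. It knows the constants in the assumptions, but neither $U$ nor the law of the data. Its \emph{error} is $\TV(\Law(\hat\theta),\pi)$. Auxiliary letters are local to the proof in which they appear.

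\section{A coefficient of dependence}\label{sec:mix}

Let $(X_n)$ be adapted to a filtration $(\mathcal G_n)$, and let $\mu_\theta$ be the law of $H(\theta,X_0)$. Let $\sigma>0$ be the noise level of Assumption \ref{as:noise} below, and let $\mathcal T$ be the optimal transport cost for $\min\{1,\|x-x'\|/\sigma\}$. The following is a variant of the coupling coefficient of \cite{DP}.

\begin{definition}
For an integer $\tau\ge1$ put
\[
\delta(\tau):=\sup_{n\geq 0}\ \sup_{\vartheta}\ \E\Big[\mathcal T\big(\Law(H(\vartheta,X_{n+\tau})\mid\mathcal G_n),\,\mu_\vartheta\big)\Big],
\]
where $\vartheta$ ranges over the $\mathcal G_n$-measurable random points of $\R^d$.
\end{definition}

\begin{example}\label{ex:mix}
For independent data $\delta(1)=0$. In general $\delta(\tau)$ is at most the $\beta$-mixing coefficient.

Now take the setting of \cite{BCMRSZ}. There $H$ is $L_2$-Lipschitz in $x$, and sigma-fields $\mathcal G_n^+$ independent of $\mathcal G_n$ are given. Comparing both laws with that of $H(\vartheta,\E[X_{n+\tau}|\mathcal G_n^+])$ gives
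\[
\delta(\tau)\le\frac{2L_2}{\sigma}\sup_n\big\|X_{n+\tau}-\E[X_{n+\tau}|\mathcal G_n^+]\big\|_1 .
\]
Conditional $L$-mixing makes the right side summable in $\tau$.
\end{example}

\begin{lemma}\label{lem:thin}
Let $u_j$ be independent and uniform in the centred ball of radius $\sigma$. Suppose that an algorithm adaptively chooses $\vartheta_1,\dots,\vartheta_N$ and uses only the vectors $H(\vartheta_j,X_{j\tau})+u_j$. Then the law of its output is within $N\sqrt d\,\delta(\tau)$ in total variation of what it would be for independent data.
\end{lemma}
\begin{proof}
The ratio of the volumes of the unit balls of $\R^{d-1}$ and $\R^d$ is at most $\sqrt d$. Hence the laws of $x+u_j$ and $x'+u_j$ are at distance at most $\sqrt d\min\{1,\|x-x'\|/\sigma\}$. Once the auxiliary randomness is frozen, $\vartheta_j$ is $\mathcal G_{(j-1)\tau}$-measurable. So the conditional law of the $j$-th vector is, on average, within $\sqrt d\,\delta(\tau)$ of $\mu_{\vartheta_j}*\Law(u_j)$. Couple the two runs step by step.
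\end{proof}

\section{Assumptions and main results}\label{sec:main}

\subsection{Dependent data}

\begin{assumption}\label{as:U}
The gradient $h$ is $L$-Lipschitz. For some $a\in(0,L]$, the inequality $\mathrm{Ent}_\pi(f^2)\le(2/a)\int\|\nabla f\|^2\rmd\pi$ holds for all smooth $f$. A point $\theta_0$ with $U(\theta_0)-\inf U\le\Delta$ is given.
\end{assumption}

The log-Sobolev inequality holds in particular when $U$ is $a$-strongly convex. We set $\kappa:=L/a$.

\begin{assumption}\label{as:noise}
There are $p\in[2,\infty]$ and $0<\sigma\le R$ such that, for all $\theta$,
\[
\Cov(H(\theta,X_0))\preceq\sigma^2I,\qquad\|H(\theta,X_0)-h(\theta)\|_p\le R .
\]
\end{assumption}

In the dependent setting of \cite{BCMRSZ} this holds for every finite $p$, with $R=2L_2\|X_0\|_p$. For an accuracy $\epsilon\in(0,1)$ define
\begin{equation}\label{ell}
\ell:=R\max\Big\{1,\ \min\Big\{\Big(\frac{R}{\epsilon\sqrt a}\Big)^{\frac1{p-1}},\Big(\frac{\sigma}{\epsilon\sqrt a}\Big)^{\frac2p}\Big\}\Big\},
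\qquad D:=2+d+\kappa+\Delta+\frac R{\sqrt L}+\frac1\epsilon .
\end{equation}
Thus $\ell=R$ when $p=\infty$. In general, discarding noise larger than $\ell$ causes a bias of order at most $\epsilon\sqrt a$.

\begin{theorem}\label{thm:main}
For each $\eta\in(0,1]$ there is a constant $C_\eta$, depending only on $\eta$, with the following property. Let Assumptions \ref{as:U} and \ref{as:noise} hold, and let $\epsilon\in(0,1)$ and $\tau\ge1$. There is a method that uses only the observations $X_\tau,X_{2\tau},\dots,X_{N\tau}$, where
\[
N\le C_\eta D^\eta\,\frac{L+\sigma^2+\ell\sqrt L}{a},
\]
and whose error is at most $\epsilon+N\sqrt d\,\delta(\tau)$.
\end{theorem}
\begin{proof} See Section \ref{sec:final}.\end{proof}

When $\kappa$ is bounded, the next theorem shows that this is optimal up to the factor $D^\eta$, jointly in $\sigma,R,p,\epsilon$ and $\tau$.

\begin{theorem}\label{thm:low1}
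Consider the Gaussian targets $U(\theta)=a\|\theta-\E X_0\|^2/2$, with $H(\theta,x)=a(\theta-x)$, $\theta_0=0$ and $\Delta=2$.
\begin{enumerate}[(i)]
\item Let $\sigma^2\ge a$, $d\ge R^2/\sigma^2$ and $\epsilon\le10^{-4}$. Suppose that a method reading $n$ observations has error at most $\epsilon$ whenever Assumption \ref{as:noise} holds and $\delta(\tau)=0$. Then, for an absolute constant $c>0$,
\[
\frac n\tau+2\ge c\Big(\frac{\sigma^2}a+\frac\ell{\sqrt a}\Big).
\]
For independent data the left side may be replaced by $n$.
\item Let $\sigma=R=10\sqrt a$ and $p=\infty$, and let $\delta_0$ be a nonincreasing sequence in $[0,1]$. Every method reading $n$ observations has error at least $\delta_0(n)/10$ for some stream with $\delta\le\delta_0$.
\end{enumerate}
\end{theorem}
\begin{proof} See Section \ref{sec:low1}.\end{proof}

\begin{corollary}
Fix a problem that satisfies Assumption \ref{as:U}, and Assumption \ref{as:noise} for every finite $p$. If $\delta(\tau)=O(\tau^{-\beta})$ with $\beta>0$, then for each $\eta>0$ the error $O(n^{-\beta+\eta})$ is attainable with $n$ observations. In the worst case the exponent $\beta$ cannot be improved.
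\end{corollary}
\begin{proof}
Fix $\eta'>0$. For large $p$, Theorem \ref{thm:main} gives $N=O(\epsilon^{-\eta'})$. Take $\tau$ of order $(N/\epsilon)^{1/\beta}$, and then $\eta'$ small. The last claim is Theorem \ref{thm:low1}(ii).
\end{proof}

So the best rate of convergence is the mixing rate of the data. If $\delta$ is only summable, as in Example \ref{ex:mix}, each interval $[T,2T]$ contains a $\tau$ with $\delta(\tau)=O(1/T)$. The error is then $O(n^{-1+\eta})$.

\subsection{Independent data}

For bounded noise the rate \eqref{rate} is optimal for every $\kappa$.

\begin{theorem}\label{thm:low2}
Let $p=\infty$, $\sigma^2\ge L$, $d\ge R^2/\sigma^2$, $\Delta=2+\log\kappa$ and $\epsilon\le10^{-4}$. Suppose that a method reading $n$ observations has error at most $\epsilon$ for all problems with independent data that satisfy Assumptions \ref{as:U} and \ref{as:noise}. Then, for every $\eta>0$,
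\[
n\ge c_\eta\,\kappa^{-\eta}\,\frac{L+\sigma^2+R\sqrt L}{a},
\]
where $c_\eta>0$ depends only on $\eta$.
\end{theorem}
\begin{proof} See Section \ref{sec:low2}.\end{proof}

The next two results are the ingredients of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:gauss}
Let $\mu$ be a law on $\R^d$ with mean $m$, covariance at most $\sigma^2I$, and centred $L^p$ norm at most $R$, where $p\ge2$. For $\ell'\ge2R$ and $\Lambda\ge1$ put
\[
n:=\lceil60\Lambda^2(1+\sigma^2+\ell')\rceil,\qquad\beta:=\min\{\ell'(R/\ell')^p,\ \sigma(R/\ell')^{p/2}\}.
\]
There is a procedure, depending only on $\sigma,R,\ell',\Lambda$, that uses at most $12n$ independent samples of $\mu$ and has the following property. The law of its output is within $Cnd\,\rme^{-\Lambda^2/2}$ in total variation of a mixture of laws $\N(m',I)$ with $\|m'-m\|\le4\beta/3$. Here $C$ is an absolute constant.
\end{theorem}

\begin{theorem}\label{thm:oracle}
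Let Assumption \ref{as:U} hold. Suppose that a query at $\theta$ returns $h(\theta)+\sqrt L\,\xi$, with a fresh $\xi$ each time. For each $\eta>0$ and each $D\ge2+d+\kappa+\Delta$, at most $C_\eta\kappa D^\eta$ queries suffice to sample from $\pi$ with error at most $1/(2D)$.
\end{theorem}

These are proved in Section \ref{sec:gauss} and in Sections \ref{sec:exch}--\ref{sec:final} respectively.

\subsection{Discussion}

\paragraph{Comparison with \cite{CCDR,OW}.}
Take $L$ and $a$ of order one, bounded noise and inverse-polynomial accuracy. If $R=O(1)$, the bound of \cite{CCDR} is $\sqrt d$ and ours is $d^{o(1)}$. If $\sigma=O(1)$ and $R\asymp\sqrt d$, the two bounds are $d$ and $d^{1/2+o(1)}$.

For $p=2$, the order $1/\epsilon$ was found in \cite{CCDR}, and the rate $\log(1+\kappa)+R^2/(a\epsilon)$ for strongly convex $U$ in fixed dimension in \cite{OW}. For bounded $\kappa$ and $\sigma^2\geq a$, our results give the rate $\sigma R/(a\epsilon)$ in every dimension $d\geq R^2/\sigma^2$, up to $D^\eta$. An earlier lower bound, in which $a$ shrinks with $\epsilon$, is in \cite{CBL}. All of these works assume independent noise.

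\paragraph{Noise correction.}
Subtracting an estimate of the minibatch covariance from the injected noise is an established idea \cite{AKW,VZT,DNR,YWLK}. It removes the leading error terms. Theorem \ref{thm:gauss} combines it with non-Gaussian random weights and with the Poisson estimator of an exponential (see \cite{BPRF}, and \cite{CCDR} for its use in sampling). This removes the error to all orders. For example, with bounded noise, a minibatch of size $\tilde O(1+\lambda\sigma^2+\sqrt\lambda R)$ simulates one exact-gradient Langevin step of size $\lambda$. Likelihood corrections with a related purpose appear in \cite{CCLZ}.

\paragraph{Exact gradients.}
The noiseless analogue of Theorem \ref{thm:oracle} is due to \cite{OAI} for $\kappa=2$, and to \cite{GYH} under a log-Sobolev inequality. From \cite{OAI} we take the overall plan. Conditional means are computed recursively, up to Gaussian noise, by Picard approximation of a transport flow and of a dynamics that preserves a Gaussian law. The cumulant bound in Lemma \ref{lem:reg}(i) is also from \cite{OAI}, and the outer loop follows \cite{GYH}. The exchange identity of Lemma \ref{lem:exch}, together with Lemma \ref{lem:koop}, replaces the centering flow of \cite{OAI}. It leads to a short proof in which no exact gradient is needed.

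In the lower bounds, the idea of hiding mass in a rare cap comes from \cite{ZS}, and our sign tests are in the spirit of fingerprinting arguments \cite{BUV}.

\paragraph{Limitations.}
The constants $C_\eta$ are large, and Theorem \ref{thm:oracle} is not meant as a practical algorithm. By \cite{ZS}, $D^\eta$ cannot be replaced by a power of $\log D$. Still, the bound of \cite{CCDR} can be better when $\epsilon$ is superpolynomially small. For large $\kappa$ we do not claim optimality within the strongly convex class, or for heavy-tailed noise, or in the joint dependence on $\kappa$ and $\tau$.

\section{Proof of main results: upper bounds}\label{sec:up}

\subsection{Proof of Theorem \ref{thm:gauss}}\label{sec:gauss}

Put $\epsilon_0:=\rme^{-\Lambda^2/2}$. We may assume $6n\epsilon_0\le1$.

\emph{Step 1: a centre.} We use the median trick, as in \cite{HS}. Let $r:=R/\sqrt{1+\ell'}\le\min\{\ell',\sqrt{\ell'}\}$. Average $\lceil8\Lambda^2\rceil$ blocks of $\lceil36(1+\ell')\rceil$ samples each. This takes at most $6n$ samples. By the inequalities of Chebyshev and Hoeffding, with probability at least $1-\rme^{-\Lambda^2}$ more than half of the averages lie within $r/3$ of $m$. Let $c$ be an average that lies within $2r/3$ of more than half of the averages. On that event such a $c$ exists and $\|c-m\|\le r$. From now on we condition on such a $c$.

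\emph{Step 2: outliers.} Discard every further sample at distance more than $2\ell'$ from $c$. A discarded sample $x$ has $\|x-m\|>\ell'$, which has probability at most $(R/\ell')^p\le1/4$. The norm of $\E[(x-m)\mathbf 1_{\{x\text{ discarded}\}}]$ is at most $\ell'(R/\ell')^p$ by the moment bound. It is also at most $\sigma(R/\ell')^{p/2}$, by Cauchy--Schwarz in each direction. So the retained samples $x_1,x_2,\dots$ are i.i.d.\ with a mean $m'$ such that $\|m'-m\|\le4\beta/3$. The vectors $v_j:=(x_j-c)/n$ satisfy
\begin{equation}\label{vj}
n\E v_j=m'-c,\qquad\|v_j\|\le\frac{2\ell'}n,\qquad\E[v_jv_j^\top]\preceq\frac{4(\sigma^2+\ell')}{3n^2}I .
\end{equation}
Only $v_1,\dots,v_{3n}$ will be used. Another $6n$ samples provide them, except with probability $\rme^{-3n/4}$.

\emph{Step 3: the output.} Let $A_j$ be the event that $j\le3n$ and $\Lambda^2\sum_{i\le j}v_iv_i^\top\preceq I/2$. Put $\bar v_j:=v_j\mathbf 1_{A_j}$. Consider the signed measure
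\[
\omega(\rmd w):=(1+w/\Lambda^2)\,\N(0,\Lambda^2)(\rmd w),\qquad\text{for which}\quad\int\rme^{\rmi zw}\omega(\rmd w)=(1+\rmi z)\rme^{-\Lambda^2z^2/2}.
\]
It has total mass one, and its negative part has mass at most $\epsilon_0$. Draw $w_1,w_2,\dots$ from its normalized positive part, and draw a Poisson variable $P$ with mean $n$. Output
\begin{equation}\label{output}
c+\sum_{j\le P}w_j\bar v_j+\Big(I-\Lambda^2\sum_{j\le P}\bar v_j\bar v_j^\top\Big)^{1/2}\xi .
\end{equation}

\emph{Step 4: its law.} Condition on the $v_j$ and on $P=k$, and replace the law of each $w_j$ by $\omega$. At most $3n$ of the $\bar v_j$ are nonzero, and $(1+2\epsilon_0)^{3n}\le\rme$. So the replacement changes the density of \eqref{output} by $O(n\epsilon_0)$ in $L^1$. The resulting signed density has Fourier transform $\rme^{\rmi\ps cz-\|z\|^2/2}\prod_{j\le k}(1+\rmi\ps{\bar v_j}z)$. It therefore equals
\[
f_k:=\prod_{j\le k}(1-\bar v_j\cdot\nabla)\,\varphi(\cdot-c).
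\]
By \eqref{output}, $f_k$ is the convolution of $\N(0,I/2)$ with a signed measure of norm at most $\rme$. Hence $\|x\cdot\nabla f_k\|_{L^1}\le4\|x\|$ for all $x$.

For $s\in[0,1]$ let $\varpi_k(s)$ be the Poisson weights with mean $ns$, let $T_s$ be translation by $(1-s)(m'-c)$, and put $F(s):=\sum_k\varpi_k(s)T_s\E f_k$. Then $F(0)=\varphi(\cdot-m')$ and $F(1)=\E f_P$. Since $f_{k+1}-f_k=-\bar v_{k+1}\cdot\nabla f_k$,
\[
F'(s)=\sum_k\varpi_k(s)\,T_s\E\big[(m'-c-n\bar v_{k+1})\cdot\nabla f_k\big]
=n\sum_k\varpi_k(s)\,T_s\E\big[(v_{k+1}-\bar v_{k+1})\cdot\nabla f_k\big].
\]
The second equality holds because $v_{k+1}$ is independent of $f_k$. It follows that
\[
\|F'(s)\|_{L^1}\le8\ell'\big(\Pb(A_{3n}^c)+\Pb(P\ge3n)\big),\qquad\text{where }\Pb(P\ge3n)\le\rme^{-n}.
\]

Finally we use the matrix Chernoff inequality \cite[Theorem 1.1]{Tropp}. If $S$ is a sum of independent positive semidefinite $d\times d$ matrices of norm at most $b$, and $\|\E S\|_{\rm op}\le u\le x$, then $\Pb(\|S\|_{\rm op}\ge x)\le d(\rme u/x)^{x/b}$. By \eqref{vj} we may take $b=4\ell'^2/n^2$, $u=1/(15\Lambda^2)$ and $x=1/(2\Lambda^2)$. This gives $\Pb(A_{3n}^c)\le d\rme^{-\Lambda^2}$. As $\ell'\le n$ and $\Lambda^2\le n$, all the errors add up to $O(nd\epsilon_0)$. \qed

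\subsection{Smoothed gradients and an exchange identity}\label{sec:exch}

We turn to Theorem \ref{thm:oracle}. By rescaling $\theta$ we assume $L=1$ in the rest of Section \ref{sec:up}.

The plan is as follows. We express a smoothed gradient, plus an exactly Gaussian noise, through one slightly less smoothed gradient and a bounded number of others that carry small weights. Iterating leads down to $h$ itself. Because the weights are small, the other gradients are needed only to a lower accuracy, and they are computed recursively.

For $0<t\le1/2$ define $U_t$ by $\rme^{-U_t}=\rme^{-U}*\N(0,tI)$, and put
\[
h_t:=\nabla U_t,\qquad\nu_{t,y}(\rmd x)\propto\rme^{-U(x)-\|x-y\|^2/(2t)}\rmd x,\qquad V(y):=\sqrt d+\|h(y)\| .
\]
The law $\nu_{t,y}$ is $(1/t-1)$-strongly log-concave, so its Poincar\'e constant is at most $2t$. For $X\sim\nu_{t,y}$ we have $h_t(y)=\E h(X)=(y-\E X)/t$ and $\nabla h_t(y)=\Cov(h(X),X)/t$. Hence $h_t$ is $2$-Lipschitz and $\|X-y\|_2\le\sqrt{2td}+t\|h_t(y)\|$. This gives
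\begin{equation}\label{basic}
\|h_t(y)\|\le2V(y),\qquad\|h_t(y)-h(y)\|\le\|X-y\|_2\le3\sqrt t\,V(y).
\end{equation}

For $0\le u<\sqrt t$ consider the probability density
\[
p_u^{t,y}(z):=\varphi(z)\exp\big(U_t(y)-U_{t-u^2}(y+uz)\big).
\]
If $A$ has this density, we call $Y=y+uA$ a \emph{step} from $(t,y)$ to $(t-u^2,Y)$. By the semigroup property, $\E\nu_{t-u^2,Y}=\nu_{t,y}$. So if $(t',Y)$ is reached by any number of steps, there is an $X\sim\nu_{t,y}$ whose law given $Y$ is $\nu_{t',Y}$. Then $Y=\E[X+t'h(X)|Y]$, and \eqref{basic} yields
\begin{equation}\label{VY}
\|V(Y)\|_2\le CV(y)
\end{equation}
with an absolute constant $C$.

Let $\Phi_u^{t,y}$ be the flow, started at $u=0$, of
\begin{equation}\label{ode}
\dot z_u=-h_{t-u^2}(y+uz_u).
\end{equation}
This is the heat-flow transport of \cite{KM}. The \emph{split norm} of a tensor is the largest operator norm of the matrices obtained by dividing its indices into two nonempty groups.

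\begin{lemma}\label{lem:reg}
For $k\ge2$ there are constants $C_k$, depending only on $k$, such that:
\begin{enumerate}[(i)]
\item $\nabla^kU_t$ has split norm at most $C_kt^{1-k/2}$ everywhere;
\item for $u\le\sqrt t/2$, the vector $\Phi_u^{t,y}(G)$ has density $p_u^{t,y}$, and $\|\partial_u^k\Phi_u^{t,y}(G)\|_2\le C_kt^{-k/2}\sqrt d$.
\end{enumerate}
\end{lemma}
\begin{proof} See Appendix \ref{app:B}.\end{proof}

Fix $t$, $y$ and $0<r'\le r\le\sqrt t/4$, and put $t':=t-r^2$. From independent $Z,G$ we make a step of size $r$ and then a step of size $r'$:
\[
A:=\Phi_r^{t,y}(Z),\qquad Y:=y+rA,\qquad A':=\Phi_{r'}^{t',Y}(G).
\]
We now take the same two increments in the opposite order. That is, we define $(Z_1,G_1)=\Psi(Z,G)$ by
\[
A'=\Phi_{r'}^{t,y}(G_1),\qquad A=\Phi_r^{t-r'^2,\,y+r'A'}(Z_1).
\]
Write $(Z_j,G_j):=\Psi^j(Z,G)$ for the iterates. Let $\mathcal R^{t,y}(z):=\Phi_{r'}^{t,y}(z)-z+r'h_t(y)$ be the remainder of the first-order Taylor expansion of the flow.

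\begin{lemma}\label{lem:exch}
Each $(Z_j,G_j)$ is standard Gaussian in $\R^{2d}$. For $k\geq1$, the $k$-th forward differences of this sequence have $L^2$ norm at most $C_kt^{k/2}\sqrt d$. For every integer $J\ge1$,
\begin{equation}\label{identity}
h_t(y)-\frac{G_J}{Jr'}=h_{t'}(Y)-\frac G{Jr'}+Q^*,
\end{equation}
where
\[
Q^*:=\frac{\mathcal R^{t,y}(G_1)-\mathcal R^{t',Y}(G)}{r'}-\frac{G_J-G-J(G_1-G)}{Jr'} .
\]
\end{lemma}
\begin{proof}
In either order, Gaussian inputs give $(A,A')$ the density
\[
\varphi(z)\varphi(z')\exp\big(U_t(y)-U_{t-r^2-r'^2}(y+rz+r'z')\big).
\]
Both constructions are bijections of $\R^{2d}$, so $\Psi$ preserves the Gaussian law.

The map $\Psi$ is a composition of four flows on $\R^{2d}$, two forward and two backward, each of duration at most $\sqrt t$. Each vector field has one zero component. Its other component is $\pm h_{\bar t}$, with $\bar t\ge t/2$, composed with an affine map whose linear part has norm at most $\sqrt t$. By Lemma \ref{lem:reg}(i), its derivative of order $k\ge1$ has split norm at most $C_k\sqrt t$. So Lemma \ref{lem:koop} applies and bounds the differences.

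The two expressions for $A'$ give
\[
G-r'h_{t'}(Y)+\mathcal R^{t',Y}(G)=G_1-r'h_t(y)+\mathcal R^{t,y}(G_1),
\]
which rearranges to \eqref{identity}.
\end{proof}

\subsection{Computing one step with exact smoothed gradients}

Fix an integer $M\ge2$. In this subsection the constants in $O(\cdot)$ depend only on $M$. A \emph{program of gain} $\beta\le1$ is a list of $O(1)$ nodes
\begin{equation}\label{program}
q_i=y+\alpha_i\,rZ+\alpha_i'\,rG+\sum_{j<i}\beta_{ij}g_j,\qquad g_i=h_{t_i}(q_i),
\end{equation}
with $t_i\in[t/2,t]$, $\alpha_i,\alpha_i'=O(1)$ and $\beta_{ij}=O(\beta)$. A \emph{readout of weight} $w$ is a sum $\sum_ic_ig_i$ with $c_i=O(w)$. None of these scalars may depend on $U$, $y$, $Z$ or $G$. By induction on $i$ and \eqref{basic}, each $g_i$ is $O(1)$-Lipschitz in $(y,rZ,rG)$, and
\begin{equation}\label{Vq}
\|V(q_i)\|_2=O(V(y)).
\end{equation}

\begin{lemma}\label{lem:prog}
Let $b\le1/4$, and let $B,J\ge1$ be integers with $J_*:=B^2J\le b/\sqrt t$. Take $r=b\sqrt t$ and $r'=r/B$. There is a program of gain $J_*t$, with readouts $P$ of weight $r^2$ and $Q$ of weight $1/B$, such that
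\[
\|y+rZ+P-Y\|_2=O(b^MV(y)),\qquad\|Q-Q^*\|_2=O(b^MV(y)/r').
\]
\end{lemma}
\begin{proof}
All errors are measured in $L^2$.

\emph{Flows.} Consider \eqref{ode} based at $(\bar t,x)$, with $\bar t\in[t',t]$, on a subinterval of $[0,r]$. Start it at either endpoint $u_0$ with density $p_{u_0}^{\bar t,x}$. Let $u_0,\dots,u_M$ be equally spaced points running from that endpoint to the other. By Lemma \ref{lem:reg}(ii) and Taylor's formula, $\dot z_u$ is within $O(r^{M+1}t^{-(M+2)/2}\sqrt d)$ of its interpolating polynomial at these points. Integrating gives
\[
z_{u_l}=z_{u_0}-\sum_{i=0}^Mw_{li}\,h_{\bar t-u_i^2}(x+u_iz_{u_i})+O(b^M\sqrt d),\qquad w_{li}=O(r).
\]
The sum is $O(r^2)$-Lipschitz in $(z_{u_i})_i$, and $r^2\le b$. The constant guess $z_{u_l}\equiv z_{u_0}$ has error $O(V(x))$, by \eqref{basic} and \eqref{VY}. So $M$ Picard iterations approximate each $z_{u_l}-z_{u_0}$ by a readout of weight $r$, with error $O(b^MV(x))$.

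Each of the four flows that make up $\Psi$ starts with the required density, conditionally on its base point. The base points satisfy \eqref{VY}. Composing the four approximations, which are Lipschitz, we get a readout $\hat\psi$ of weight $r$ in a program of gain $r^2$. It is $O(r^2)$-Lipschitz in $(Z,G)$. At a standard Gaussian argument it is within $O(b^MV(y))$ of $\psi:=\Psi-\mathrm{id}$. The first flow alone gives $P$.

\emph{Iterates.} Write $\omega_j=(Z_j,G_j)$, so that $\omega_j=\omega_0+\sum_{i<j}\psi(\omega_i)$. By Newton's forward formula, a sequence whose $(M+1)$-th differences are bounded by $e$ stays within $O(J_*^{M+1}e)$, on $[0,MJ_*]$, of the polynomial of degree $M$ that matches its first $M+1$ terms. Apply this to $\psi(\omega_i)=\omega_{i+1}-\omega_i$, for which Lemma \ref{lem:exch} gives $e=O(t^{(M+2)/2}\sqrt d)$. Interpolate at $0,J_*,\dots,MJ_*$ and sum. Since $J_*\sqrt t\le b$, we get
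\[
\omega_{lJ_*}=\omega_0+\sum_{i=0}^Mw'_{li}\,\psi(\omega_{iJ_*})+O(b^M\sqrt d),\qquad w'_{li}=O(J_*),\quad l\le M.
\]
Each $\omega_j$ is standard Gaussian, so replacing $\psi$ by $\hat\psi$ costs $O(J_*b^MV(y))$. The sum then has Lipschitz constant $O(J_*r^2)=O(b)$, and the constant guess has error $O(\sqrt d)$. So $M$ Picard iterations approximate $\omega_{lJ_*}-\omega_0$ by readouts of weight $J_*r$, with error $O(J_*b^MV(y))$. The resulting program has gain $J_*t$.

\emph{Remainders.} There are coefficients $c_l=O(B^{-2})$ and $c_l'=O(B^{-4})$ such that every polynomial $f$ of degree at most $M$ satisfies
\begin{align*}
f(r')-f(0)-r'f'(0)&=\sum_{l=1}^Mc_l\,\big(f(lr/M)-f(0)\big),\\
f(J)-f(0)-J(f(1)-f(0))&=\sum_{l=1}^Mc_l'\,\big(f(lJ_*)-f(0)\big).
\end{align*}
Indeed, both left sides vanish on affine functions. On $(u/r)^k$ and $(j/J_*)^k$ with $k\ge2$, they lie in $[0,B^{-2}]$ and $[0,B^{-4}]$ respectively.

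Apply the first formula to the Taylor polynomials at $0$ of $u\mapsto\Phi_u^{t,y}(G_1)$ and $u\mapsto\Phi_u^{t',Y}(G)$. These have error $O(b^M\sqrt d)$ on $[0,r]$. Together with the first part of the proof, this approximates each $\mathcal R/r'$ by a readout of weight $B^{-2}r/r'=1/B$.

Apply the second formula to the Newton polynomial of $j\mapsto G_j$. It is exact at $0$ and $1$, and has error $O(b^M\sqrt d)$ on $[0,MJ_*]$. This approximates the last term of $Q^*$ by a readout of weight $B^{-4}J_*r/(Jr')=1/B$. In both cases the error is $O(b^MV(y)/r')$.
\end{proof}

\subsection{Running the programs with noisy gradients}

Fix an integer $m\ge200$. From now on all constants may depend on $m$, and $o(\cdot)$ refers to $D\to\infty$. We may assume that $D$ exceeds a threshold depending on $m$. Set
\[
b=D^{-1/m^3},\quad B=\lceil D^{20/m^2}\rceil,\quad K=m^2,\quad M=40m^3,\quad t_{\max}=B^{-8m},\quad t_{\min}=B^{-K}.
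\]
Let $n=\lceil b^{-2}K\log B\rceil$. Then $nb^{-6}=o(\sqrt B)$ and $D^{20}\le B^K=O(D^{20})$. For integers $k\le K$, with $k_+=\max\{k,0\}$, put
\[
s_k=B^{4\lceil k_+/m\rceil},\qquad\rho_k=b^{1+k_+/(2K)} .
\]

Call $x+s\xi$ a \emph{version of $x$ at level $s$}. Two operations on versions need no knowledge of $x$. We can \emph{raise} the level by adding noise. We can also \emph{split} a version into $j$ independent versions at level $s\sqrt j$, by adding $s\sqrt j\,(\xi_i-\bar\xi)$ for $i\le j$. Here the $\xi_i$ are fresh and $\bar\xi$ is their average.

\begin{lemma}\label{lem:rec}
For each integer $k\le K$ and each $t\le t_{\max}$ there is a randomized map $S_{k,t}$ on $\R^d$ that makes $O(n^{k_+})$ queries to the oracle of Theorem \ref{thm:oracle} and has the following properties.
\begin{enumerate}[(a)]
\item When all its randomness, including the oracle noise, is frozen, $S_{k,t}$ is $2$-Lipschitz.
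\item For all $y$, \ $W_2\big(\Law(S_{k,t}(y+\rho_k\sqrt t\,\xi)),\ \N(h_t(y),s_k^2I)\big)=O(B^{-k/2}V(y))$.
\end{enumerate}
Moreover, given $y$, one can sample with $O(n^K)$ queries from a law within $O(D^{-10}V(y))$ of $\nu_{t_{\max},y}$ in $W_2$.
\end{lemma}
\begin{proof}
If $k\le0$ or $t\le t_{\min}$, query the oracle at the input and raise the level to $s_k$. By \eqref{basic} the error is $O(\sqrt t\,V(y))$, which suffices.

Otherwise we use induction on $k$. Put $s:=s_{k-m}=s_k/B^4$, and take the program of Lemma \ref{lem:prog} with $J=\lfloor b^2/(B^2s\sqrt t)\rfloor$. This is allowed, because $B^2s\sqrt t\le B^{-2}\le b^2$ and $J_*\sqrt t\le b^2$. The gain $\beta=J_*t$ satisfies
\begin{equation}\label{par}
r^2\le\beta\le\frac{b^2\sqrt t}s\le B^{-4m},\qquad\text{and}\qquad\frac1{Jr'}\le\frac{2s_k}{Bb^3},\qquad\frac{b^M}{r'}\le B^{-K}.
\end{equation}

\emph{One step.} The input is a version of $y$ at level $\rho_k\sqrt t=o(r)$. Split it into $O(1)$ versions. Raise one of them to level $r$ and call the result $x=y+rZ$; this defines $Z$. Draw $G$. After substituting $rZ=x-y$, each node \eqref{program} is a linear combination of the known vectors $x,G$ and the unknown vectors $y,g_j$.

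Treat the nodes in order. At node $i$, form two versions of $q_i$ from versions of $y$ and of the earlier $g_j$ that have not been used before. By \eqref{par} their level is $O(\rho_k\sqrt t+\beta s)=o(\rho_{k-1}\sqrt t)$. So we can raise them to the levels $\rho_{k-m}\sqrt{t_i}$ and $\rho_{k-1}\sqrt{t_i}$, and feed them to $S_{k-m,t_i}$ and $S_{k-1,t_i}$ respectively.

The first answer has less noise. We split it into $O(1)$ versions, to be used in later nodes and in $P$. The second answer is more accurate, and we use it only in $Q$. Let $\tilde P$ and $\tilde Q$ be the readouts so obtained. The level of $\tilde P$ is $O(r^2s)=o(\rho_k\sqrt t)$. The step returns
\begin{itemize}
\item a \emph{position}, which is $x+\tilde P$ raised to level $\rho_k\sqrt{t'}$, and
\item an \emph{increment}, which is $\tilde Q-G/(Jr')$.
\end{itemize}
By (a) for the smaller indices, the position is $(1+O(r^2))$-Lipschitz in the input, and the increment is $O(1/B)$-Lipschitz.

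\emph{Error of one step.} Given $(Z,G)$, all the $q_i$ and $g_i$ are deterministic. We claim that, on an enlarged probability space, each stored and unused vector is an exact version at its nominal level plus an error, and that the noises of these versions are independent of each other and of $(Z,G)$. The errors are zero for versions of $y$. In $L^2$ they are $O(B^{-(k-m)/2}V(y))$ for first answers and $O(B^{-(k-1)/2}V(y))$ for second answers.

Assume that this holds before node $i$. Then each of the two new inputs is an exact version of $q_i$ plus an error $O(\beta B^{-(k-m)/2}V(y))=O(B^{-k/2}V(y))$. By (a), removing this error changes the answer by at most twice as much. The answer to the exact version depends only on $q_i$, on noises that are used nowhere else, and on fresh randomness. By (b) and \eqref{Vq}, it can therefore be coupled, with the claimed error, to a version of $g_i$ whose noise is independent of $(Z,G)$ and of all stored noises. Splitting preserves the claim, so it holds after node $i$.

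By Lemma \ref{lem:prog} and \eqref{par}, the position and the increment therefore equal
\begin{equation}\label{onestep}
Y+\rho_k\sqrt{t'}\,\xi'\qquad\text{and}\qquad Q^*-\frac G{Jr'}+\varsigma\xi''=h_t(y)-h_{t'}(Y)-\frac{G_J}{Jr'}+\varsigma\xi'',
\end{equation}
up to errors $O(B^{-(k+1)/2}V(y))$. The equality is \eqref{identity}. Here $Z,G,\xi',\xi''$ are independent, and $\varsigma=O(s_k/B)$ is a known number.

\emph{The map $S_{k,t}$.} Repeat the step, with the position as the new input and $t'=(1-b^2)t$ in place of $t$, until the time is at most $t_{\min}$. This takes at most $n$ steps. Query the oracle at the last position and add all the increments to the answer.

The values of $r^2$ sum to at most $t_{\max}$, so every composition of the position maps is $(1+o(1))$-Lipschitz. The sum is thus $(1+o(1))(1+O(n/B))$-Lipschitz, which proves (a).

At each step, replace the actual input by the exact version from \eqref{onestep}. By the Lipschitz bounds and \eqref{VY}, the errors of the last position and of the sum of the increments are $O(nB^{-(k+1)/2}V(y))=O(B^{-k/2}V(y))$. By \eqref{basic}, the final query adds an error $O(\sqrt{t_{\min}}\,V(y))$.

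Up to these errors, the sum telescopes to $h_t(y)$, plus the last oracle noise, plus the sum over all steps of $\varsigma\xi''-G_J/(Jr')$. Conditionally on the variables $Z,G,\xi''$ of the earlier steps, each such term is a centred isotropic Gaussian with a known deterministic variance, by Lemma \ref{lem:exch}. So these terms are independent. By \eqref{par} the total variance is $1+O(ns_k^2B^{-2}b^{-6})\le s_k^2$. Raising the level to $s_k$ gives (b). There are $O(n)$ calls to maps of smaller index, which gives the query count.

For the last assertion, run $S_{K,t_{\max}}$ on $y+\rho_K\sqrt{t_{\max}}\,\xi$ and return its last position. It is within $O(B^{-K/2}V(y))$ of the end point $Y$ of a chain of exact steps ending at a time at most $t_{\min}$. By \eqref{basic} and \eqref{VY}, $Y$ is within $O(B^{-K/2}V(y))$ of some $X\sim\nu_{t_{\max},y}$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:oracle} and \ref{thm:main}}\label{sec:final}

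\begin{proof}[\bf Proof of Theorem \ref{thm:oracle}]
Let $t=t_{\max}$, so that $1/t=O(D^{160/m})=O(D)$. The proximal sampler \cite{LST} alternates $y_j\sim\N(x_j,tI)$ and $x_{j+1}\sim\nu_{t,y_j}$. Under Assumption \ref{as:U}, \cite[Theorem 3]{CCSW} gives
\[
\KL(\Law(x_j)|\pi)\le(1+at)^{-2j}\,\KL(\Law(x_0)|\pi).
\]
Take $x_0\sim\N(\theta_0,I)$. The covariance of $\pi$ is at most $\kappa I$, so the differential entropy of $\pi$ exceeds that of $x_0$ by at most $\frac d2\log\kappa$. Hence
\[
\KL(\Law(x_0)|\pi)\le\E U(x_0)-\inf U+\tfrac d2\log\kappa\le\Delta+\tfrac d2(1+\log\kappa)\le D^2 .
\]
So after $j_*=\lceil6\kappa t^{-1}\log D\rceil$ rounds the error is at most $D^{-2}$.

Integration by parts gives $\int\|h\|^2\rmd\pi\le d$. With Talagrand's inequality $W_2^2(\cdot,\pi)\le2\kappa\,\KL(\cdot|\pi)$ (see \cite{BGL}), this gives $\E V(y_j)=O(D^2)$ along the exact chain.

Replace each draw from $\nu_{t,y_j}$ by the approximation of Lemma \ref{lem:rec}, and add $D^{-2}\xi$ to the final point. Each approximate draw is then followed by Gaussian noise of level at least $D^{-2}$. Such noise turns a $W_2$ error $e$ into a total variation error of at most $D^2e$. Summing along the exact chain, the replacements cost $O(j_*D^{-6})=O(D^{-3})$.

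A shift of $\pi$ by $x$ costs at most $\frac12\int|\ps xh|\,\rmd\pi$ in total variation. So the final noise costs at most $D^{-2}\sqrt d$. The total error is $O(D^{-3/2})\le1/(2D)$. The number of queries is $O(j_*n^K)=O(\kappa D^{164/m})$, and $m$ is arbitrary.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:thin} it is enough to reach error $\epsilon$ with independent data, with $(2\sigma,2R)$ in place of $(\sigma,R)$. Theorem \ref{thm:oracle} gives a sampler with error at most $\epsilon/2$ that makes at most $T:=\lceil C\kappa D^{\eta/2}\rceil\ge\kappa$ queries.

Answer each query by Theorem \ref{thm:gauss}, with $\ell'=2z\ell$ and $z=8\sqrt{aT}\ge8$. By \eqref{ell} and $p\ge2$,
\[
\beta\le\frac2z\min\{\ell(R/\ell)^p,\ \sigma(R/\ell)^{p/2}\}\le\frac{2\epsilon\sqrt a}z=\frac\epsilon{4\sqrt T}.
\]
The numbers $T,\sigma,\ell'$ are bounded by a polynomial in $D$. So, with $\Lambda^2=O(\log D)$, the answer at $\theta$ is within $\epsilon/(4T)$ in total variation of a mixture as in Theorem \ref{thm:gauss}. By convexity, this mixture has relative entropy at most $\beta^2$ with respect to $\N(h(\theta),I)$.

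Passing from the actual answers to the mixtures costs $\epsilon/4$. By the chain rule and Pinsker's inequality, passing from the mixtures to the Gaussian oracle costs at most $\beta\sqrt T\le\epsilon/4$. The number of observations used is
\[
O\big(T(1+\sigma^2+\ell')\log D\big)=O\big(\kappa D^\eta(1+\sigma^2+\ell)\big).
\]
This is the stated bound for $L=1$.
\end{proof}

\section{Proof of main results: lower bounds}\label{sec:low}

\subsection{Proof of Theorem \ref{thm:low1}}\label{sec:low1}

By scaling we take $a=1$. An answer reveals exactly $X_j$. We begin with independent data.

\emph{The term $\sigma^2$.} Let $X_j=\pm\frac\sigma2e_1$, with mean $e_1/4$ in one problem and $-e_1/4$ in another. The two laws of $X_j$ have relative entropy $O(\sigma^{-2})$, while the two targets are at distance more than $0.19$. Pinsker's inequality gives $n\ge c\sigma^2$.

\emph{The term $\ell$.} Write $\ell=Rz$. Since $\epsilon\le\sigma\le R$, the number $z\ge1$ is the minimum in \eqref{ell}. Put
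\[
x=24\epsilon,\qquad\ell_0=\ell/200,\qquad k=\lceil(x\ell_0/\sigma^2)^2\rceil,\qquad q=x\sqrt k/\ell_0 .
\]
From $z\le\sigma/\epsilon$ we get $k\le d$. Also
\[
q\le\max\{2x/\ell_0,\ 2x^2/\sigma^2\}\le\min\{1,\ 9600z^{-p}\},
\]
where $z^{-p}=1$ if $p=\infty$.

For $s\in\{\pm1\}^k$, let $X_j=\ell_0s_Ie_I$ with probability $q$, where $I$ is uniform in $\{1,\dots,k\}$, and let $X_j=0$ otherwise. The mean is $xs/\sqrt k$. The covariance has norm at most $q\ell_0^2/k\le\sigma^2$. The centred $L^p$ norm is at most $2\ell_0q^{1/p}\le R$.

Let $s$ be uniform, and consider the test function
\[
f_s(\theta):=\sin\Big(k^{-1/2}\sum_{i\le k}s_i\,\mathrm{sgn}(\theta_i)\Big).
\]
Given the data and the output, the signs that did not appear in the data are independent and symmetric. On average at most $nq$ signs appear. As $|\E\sin(u+W)|\le|u|$ for symmetric $W$, we get $\E f_s(\hat\theta)\le nq/\sqrt k=nx/\ell_0$.

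Under the target, the variables $s_i\,\mathrm{sgn}(\theta_i)$ are independent signs with a mean $\mu$ between $0.79x/\sqrt k$ and $0.8x/\sqrt k$. Hence
\[
\int f_s\,\rmd\pi=\mathrm{Im}\big(\cos k^{-1/2}+\rmi\mu\sin k^{-1/2}\big)^k .
\]
The power has modulus at least $\cos1$. Its argument $k\arctan(\mu\tan k^{-1/2})$ lies in $[0.78x,1.25x]$. So the integral is at least $x/3$. Therefore $2\epsilon\ge x/3-nx/\ell_0$, which means $n\ge\ell_0/4$.

\emph{Dependence.} Repeat each of the independent observations $\tau$ times, and shift the blocks by a uniform phase, which we include in $\mathcal G_0$. The resulting stream is stationary and has $\delta(\tau)=0$. Any $n$ consecutive terms contain at most $n/\tau+2$ independent observations. This proves (i).

For (ii), let $q=\delta_0(n)/5$ and use blocks of length $n$. Each block has the value $10e_1$ with probability $q$, and $0$ otherwise. Then $\delta(\tau)\le2q$ for $\tau<n$ and $\delta(\tau)=0$ for $\tau\ge n$. The first $n$ observations agree with those of the zero stream with probability at least $1-2q$. The two targets are at distance at least $3q$. So one of the two errors is at least $q/2$. \qed

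\subsection{Proof of Theorem \ref{thm:low2}}\label{sec:low2}

Theorem \ref{thm:low1}(i) gives $n\ge c\sigma^2/a\ge cL/a$, and it also settles the case of bounded $\kappa$. It remains to obtain the term $R\sqrt L/a$ for large $\kappa$. Fix $\eta<1/2$; constants may depend on it.

\emph{The targets.} Let $\chi(u)=\tanh(Bu)$, with $B\ge1$ so large that $\chi$ has variance at least $1-\eta$ under $\N(0,1)$. Define $t$ and $A$ by
\[
A=(1+2\eta)t^2/2,\qquad\kappa=36B^2t^6\rme^A .
\]
Then $t$ is large. After rescaling we have $L=36B^2t^6$ and $a=\rme^{-A}$. Let $k=\lceil R^2/\sigma^2\rceil\le d$. If $k<t^8$, then $R\sqrt L\le t^4\sigma^2$ and we are done. So assume $k\ge t^8$. For $s\in\{\pm1\}^k$ put
\[
\Xi_s(\theta)=\frac1{\sqrt k}\sum_{i\le k}s_i\chi(\theta_i),\qquad F(u)=\frac A{1+\rme^{-t(u-t)}},\qquad U_s(\theta)=\frac{\|\theta\|^2}2-F(\Xi_s(\theta)).
\]
We have $0<F'(u)\le t^3\min\{1,\rme^{t(u-t)}\}$ and $|F''|\le tF'$. So $\nabla U_s$ is $L$-Lipschitz. Since $0\le F\le A$, the Holley--Stroock perturbation lemma (see \cite{BGL}) gives Assumption \ref{as:U}, with $\theta_0=0$.

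By the moderate deviation principle \cite[Theorem 3.7.1]{DZ}, the standard Gaussian measure of $\{\Xi_s\ge t+1\}$ is at least $\exp(-(1+o(1))t^2/(2-2\eta))$. On this set $F\ge A-1$, whereas $F\le1$ on $\{\Xi_s\le t-1\}$. As $1+2\eta>1/(1-\eta)$,
\begin{equation}\label{cap}
\pi_s(\Xi_s>t-1)=1-o(1)\qquad(t\to\infty).
\end{equation}

\emph{The noise.} The answer at $\theta$ is $\theta-\frac R2\varsigma e_I$, where $I$ is uniform in $\{1,\dots,k\}$ and $\varsigma$ is a sign. With probability
\[
c_s(\theta):=2B\sqrt k\,F'(\Xi_s(\theta))/R\le1/2
\]
the query is a \emph{hit}. In that case $\varsigma$ is $s_I$ times a random sign of mean $\chi'(\theta_I)/B$. Otherwise $\varsigma$ is a fair sign. The answer has mean $\nabla U_s(\theta)$ and satisfies Assumption \ref{as:noise} with $p=\infty$.

\emph{Two experiments.} Let $J=\lfloor\sqrt k/10\rfloor$. Let $s^0$ be uniform in $\{\pm1\}^k$, and let $(I_l,\varsigma_l)_{l\ge1}$ be independent uniform pairs of an index and a sign. For $l\le J$, obtain $s^l$ from $s^{l-1}$ by setting coordinate $I_l$ to $\varsigma_l$. Then $s:=s^J$ is uniform and independent of $(I_l)$.

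In both experiments, the $l$-th hit is answered with $I=I_l$ and with $\varsigma_l$ in place of $s_I$. The other queries get fresh uniform pairs. In the first experiment the probability of a hit is $c_s(\theta)$. In the second it is $c_{s^{l\wedge J}}(\theta)$, where $l$ is the number of earlier hits.

The first experiment agrees with a true run on $U_s$, unless there are more than $J$ hits or two of $I_1,\dots,I_J$ coincide. The latter has probability at most $1/200$.

In the second experiment each pair $(I,\varsigma)$ is uniform given $s^0$ and the past. So the queries $\vartheta_j$ and the output are independent of $s^0$, and $\Xi_{s^0}$ is $1$-sub-Gaussian at each of these points. Also $|\Xi_{s^l}-\Xi_{s^{l'}}|\le1$ for $l,l'\le J$. Hence $\Pb(\Xi_s(\hat\theta)>t-1)=o(1)$, and the hit probability $c_j$ of the $j$-th query satisfies
\[
\E c_j\le\bar c:=2B\sqrt k\,t^3\rme^{t-t^2/2}/R .
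\]

\emph{Comparison.} Let $\zeta_j:=\Xi_s(\vartheta_j)-\Xi_{s^{l\wedge J}}(\vartheta_j)$, so that $|\zeta_j|\le1$. Since $\log F'$ is $t$-Lipschitz, the relative entropy between the two laws of the $j$-th hit indicator is at most
\[
2(c_j-c_s(\vartheta_j))^2/c_s(\vartheta_j)\le2t^2\rme^{3t}c_j\zeta_j^2 .
\]
In the second experiment the unused pairs are independent of $s^0$ and of the past. Each of them changes the current value $\Xi$ at $\vartheta_j$ by at most $2/\sqrt k$, with conditional mean $-\Xi/k$. Therefore
\[
\E[\zeta_j^2\mid s^0,\text{past}]\le8J/k+2(J/k)^2(|\Xi_{s^0}(\vartheta_j)|+1)^2 .
\]
This is at most $k^{-1/2}$ unless $|\Xi_{s^0}(\vartheta_j)|>k^{1/4}$. That event has probability at most $2\rme^{-\sqrt k/2}\le k^{-1/2}\rme^{-t^2}$. So $\E[c_j\zeta_j^2]\le2\bar c/\sqrt k$. By the chain rule, the relative entropy of the second experiment with respect to the first is at most $4t^2\rme^{3t}n\bar c/\sqrt k$.

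Suppose that $n\le R\,\rme^{t^2/2-5t}$. Then this entropy is $o(1)$. So is the probability of more than $J$ hits in the second experiment, which is at most $n\bar c/J$. Hence a true run with uniform $s$ has $\Pb(\Xi_s(\hat\theta)>t-1)\le1/200+o(1)$. This contradicts \eqref{cap}. We conclude that, for large $\kappa$,
\[
n>R\,\rme^{t^2/2-5t}\ge\kappa^{-3\eta}R\sqrt L/a.
\]
Since $\eta$ is arbitrary, the theorem follows. \qed

\appendix

\section{A technical result}\label{app:A}

For a smooth map $f:\R^n\to\R^n$ and $k\ge1$, put $[f]_k:=\sup_x\sup_{\|v\|=1}\|\nabla^k\ps vf(x)\|$. This is at most the supremum of the split norm of $\nabla^kf$.

\begin{lemma}\label{lem:koop}
Let $t\le1$. Let $\Psi$ be the end map of the flow of a time-dependent vector field $f_u$ with $\int[f_u]_k\,\rmd u\le c_kt$ for all $k\ge1$. Suppose that $\Psi$ preserves the standard Gaussian law on $\R^n$. Then the $k$-th forward differences of $j\mapsto\Psi^j(\xi)$ have $L^2$ norm at most $C_kt^{k/2}\sqrt n$, where $C_k$ depends only on $k$ and on the sequence $(c_i)$.
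\end{lemma}
\begin{proof}
By Fa\`a di Bruno's formula, $\nabla^k(\phi\circ f)$ is a sum of terms $\nabla^j\phi(f)[\nabla^{k_1}f,\dots,\nabla^{k_j}f]$ with $k_1+\dots+k_j=k$. Operator norms multiply under tensor products, so such a term has norm at most $\|\nabla^j\phi(f)\|\prod_i[f]_{k_i}$. Induction on $k$ and Gr\"onwall's lemma then give $[\Psi-\mathrm{id}]_k\le C_kt$.

Let $\mathcal K\phi:=\phi\circ\Psi$. This is an isometry of Gaussian $L^2$. The same formula gives
\begin{equation}\label{comm}
\|\nabla^k\mathcal K\phi-\mathcal K\nabla^k\phi\|_2\le C_kt\sum_{1\le j\le k}\|\nabla^j\phi\|_2 .
\end{equation}
Let $b_l$ be the norm of $\mathcal K-I$ on the $l$-th Wiener chaos, so that $b_0=0$. For $\phi$ in that chaos, $l\,\E[\phi\psi]=\E\ps{\nabla\phi}{\nabla\psi}$. So for $l\ge1$, by \eqref{comm},
\begin{align*}
\|\mathcal K\phi-\phi\|_2^2&=2\E[\phi(\phi-\mathcal K\phi)]=\tfrac2l\,\E\ps{\nabla\phi}{\nabla\phi-\nabla\mathcal K\phi}\\
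&\le\tfrac1l\|\mathcal K\nabla\phi-\nabla\phi\|_2^2+\tfrac{Ct}l\|\nabla\phi\|_2^2\le(b_{l-1}^2+Ct)\|\phi\|_2^2 .
\end{align*}
Thus $b_l\le\sqrt{Ctl}$.

Write $\|\phi\|_{(k)}:=\sum_{j\le k}\|\nabla^j\phi\|_2$. For a general $\phi$ with chaos components $\phi_l$, Cauchy--Schwarz gives
\[
\|\mathcal K\phi-\phi\|_2\le C\sqrt t\,\Big(\sum_ll^3\|\phi_l\|_2^2\Big)^{1/2}\le C\sqrt t\,\|\phi\|_{(3)} .
\]
With \eqref{comm} this yields $\|(\mathcal K-I)\phi\|_{(k)}\le C_k\sqrt t\,\|\phi\|_{(k+3)}$. Iterate, starting from a coordinate function, and sum the squares over the $n$ coordinates.
\end{proof}

\section{Proof of the regularity estimates}\label{app:B}

\begin{proof}[Proof of Lemma \ref{lem:reg}(i)]
This argument is from \cite{OAI}; we include it for completeness. Let $X\sim\nu_{t,y}$ and $S=(X,h(X))/\sqrt t$. Then $S$ satisfies a Poincar\'e inequality with constant $4$. Differentiating $h_t(y)=\E h(X)$ shows that $\nabla^kU_t(y)$ is $t^{1-k}$ times the joint cumulant of $h(X)$ and $k-1$ copies of $X$. So it is $t^{1-k/2}$ times a block of the $k$-th cumulant tensor of $S$. It suffices to bound the split norm of that tensor.

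Let $\Gamma(\alpha)=\log\E\rme^{\ps\alpha S}$, and define the Appell tensors $A_j$ by
\[
\rme^{\ps\alpha x-\Gamma(\alpha)}=\sum_{j\ge0}A_j(x)[\alpha^{\otimes j}]/j!\,.
\]
For a symmetric tensor $T$ of order $j\ge1$ we have $\E A_j(S)[T]=0$ and $\partial_iA_j[T]=jA_{j-1}[T(e_i,\cdot)]$. Repeated use of the Poincar\'e inequality gives $\|A_j(S)[T]\|_2\le2^jj!\,\|T\|$. So $B_{ij}:=\E[A_i(S)\otimes A_j(S)]$, viewed as a matrix, has operator norm at most $2^{i+j}i!j!$. Now
\[
\Gamma(\alpha+\alpha')-\Gamma(\alpha)-\Gamma(\alpha')=\log\Big(1+\sum_{i,j\ge1}\frac{B_{ij}[\alpha^{\otimes i},\alpha'^{\otimes j}]}{i!\,j!}\Big).
\]
Compare the terms of bidegree $(i,j)$. The cumulant tensor of order $i+j$, split into $i$ and $j$ indices, is a universal linear combination of tensor products of the matrices $B_{i'j'}$, with indices permuted within each side. This bounds its operator norm.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reg}(ii)]
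Replace $U$ by $U(y+\sqrt t\,\cdot)$ and $u$ by $u/\sqrt t$. We may then take $y=0$, $t=1$ and $u\le1/2$. Let $T_k(u,z):=(\nabla^kU_{1-u^2})(uz)$. By (i), $T_k$ has split norm at most $C_k$ for $k\ge2$. Moreover $\|T_2\|_{\rm op}\le1$ and $\nabla T_k=uT_{k+1}$. All functions below are smooth with polynomial growth.

The adjoint of $\nabla$ in $L^2(p_u)$ is
\[
\nabla^*\psi=\ps{z+uT_1}\psi-\mathrm{div}\,\psi .
\]
From $\partial_sU_s=\frac12(\mathrm{tr}\,\nabla^2U_s-\|\nabla U_s\|^2)$ we get $\partial_u\log p_u=-\nabla^*T_1$, that is, $\partial_up_u=\mathrm{div}(p_uT_1)$. This is the continuity equation for \eqref{ode}, whose vector field is Lipschitz. The first claim follows.

Let $\mathcal D:=\partial_u-T_1\cdot\nabla$ be the derivative along the flow. It remains to show that $\|\mathcal D^kz_i\|_{L^2(p_u)}\le C_k$ for $k\ge2$ and each coordinate $i$. Differentiating the equation for $U_s$ in space gives
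\begin{equation}\label{DT}
\mathcal DT_k=\nabla^*T_{k+1}+u\sum_S\sum_{j=1}^dT_{S,j}\,T_{S^c,j}.
\end{equation}
Here $S$ runs over the nonempty proper subsets of the $k$ indices, and $T_{S,j}$ is $T_{|S|+1}$ with the indices $S$ and $j$.

Call the following operators on tensor-valued functions \emph{elementary}:
\begin{itemize}
\item $\nabla$, which adds an index, and $\nabla^*$, which removes one;
\item permutations of indices, and multiplication by $u$;
\item $\mathcal M_{i,j}$ for $i,j\ge1$, which contracts $i$ indices of its argument with $T_{i+j}$ and creates $j$ new ones.
\end{itemize}
A \emph{word} is a composition of elementary operators. Let $\|\psi\|_{(l)}:=\sum_{j\le l}\|\nabla^j\psi\|_{L^2(p_u)}$.

Each elementary operator is bounded from $\|\cdot\|_{(l+1)}$ to $\|\cdot\|_{(l)}$, uniformly in $d$ and $u$. For $l=0$ this follows from the split norm bounds and from
\[
\E(\nabla^*\psi)^2=\E\ps\psi{(I+u^2T_2)\psi}+\E\sum_{i,j}\partial_i\psi_j\,\partial_j\psi_i .
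\]
For larger $l$ it follows by induction from $\nabla\mathcal M_{i,j}=\mathcal M_{i,j}\nabla+u\mathcal M_{i,j+1}$ and $\nabla\nabla^*=\nabla^*\nabla+I+u^2\mathcal M_{1,1}$. In these identities each operator acts on the appropriate indices.

Next, the commutator of $\mathcal D$ with an elementary operator is a finite sum of words. Direct differentiation, with $\mathcal DT_1=\nabla^*T_2$, gives
\[
[\mathcal D,\nabla]=u\mathcal M_{1,1}\nabla,\qquad[\mathcal D,\nabla^*]=u\nabla^*\mathcal M_{1,1}.
\]
The operator $[\mathcal D,\mathcal M_{i,j}]$ is contraction with $\mathcal DT_{i+j}$. By the product rule, the first term of \eqref{DT} contributes $\nabla^*\mathcal M_{i,j+1}+\mathcal M_{i+1,j}\nabla$.

Consider a term $T_{S,\cdot}\,T_{S^c,\cdot}$ of \eqref{DT}. The sets $S$ and $S^c$ are nonempty, and so are the sets of contracted and of created indices. Hence one of the two factors has a contracted index while the other has a created index. Apply the former factor first, letting it create the shared index. Then apply the latter, letting it contract the shared index. This writes the term as a product of two operators $\mathcal M$.

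Finally, $\mathcal D^2z_i=-\nabla^*\mathcal M_{1,1}e_i$, where $e_i$ is a constant vector field and $\mathcal De_i=0$. By induction, $\mathcal D^kz_i$ is a signed sum of words applied to $e_i$. Their number and length depend only on $k$. Since $\|e_i\|_{(l)}=1$ for all $l$, the bound follows.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AKW} S. Ahn, A. Korattikara and M. Welling. Bayesian posterior sampling via stochastic gradient Fisher scoring. \emph{ICML}, 2012.

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux. \emph{Analysis and Geometry of Markov Diffusion Operators}. Springer, 2014.

\bibitem{BCMRSZ} M. Barkhagen, N. H. Chau, \'E. Moulines, M. R\'asonyi, S. Sabanis and Y. Zhang. On stochastic gradient Langevin dynamics with dependent data streams in the logconcave case. \emph{Bernoulli} 27, 2021. arXiv:1812.02709.

\bibitem{BPRF} A. Beskos, O. Papaspiliopoulos, G. O. Roberts and P. Fearnhead. Exact and computationally efficient likelihood-based estimation for discretely observed diffusion processes. \emph{J. R. Stat. Soc. B} 68, 2006.

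\bibitem{BUV} M. Bun, J. Ullman and S. Vadhan. Fingerprinting codes and the price of approximate differential privacy. \emph{STOC}, 2014.

\bibitem{CBL} N. S. Chatterji, P. L. Bartlett and P. M. Long. Oracle lower bounds for stochastic gradient sampling algorithms. \emph{Bernoulli} 28, 2022.

\bibitem{CMRSZ} N. H. Chau, \'E. Moulines, M. R\'asonyi, S. Sabanis and Y. Zhang. On stochastic gradient Langevin dynamics with dependent data streams: the fully nonconvex case. \emph{SIAM J. Math. Data Sci.} 3, 2021.

\bibitem{CCDR} F. Chen, S. Chewi, C. Daskalakis and A. Rakhlin. High-accuracy log-concave sampling with stochastic queries. arXiv:2602.14342, 2026.

\bibitem{CCLZ} F. Chen, S. Chewi, J. Lu and M. S. Zhang. High-accuracy simulation of Picard HMC, part I: Gaussian cloud correction. arXiv:2609.38710, 2026.

\bibitem{CCSW} Y. Chen, S. Chewi, A. Salim and A. Wibisono. Improved analysis for a proximal algorithm for sampling. \emph{COLT}, 2022.

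\bibitem{DK} A. S. Dalalyan and A. Karagulyan. User-friendly guarantees for the Langevin Monte Carlo with inaccurate gradient. \emph{Stochastic Process. Appl.} 129, 2019.

\bibitem{DNR} A. Das, D. Nagaraj and A. Raj. Utilising the CLT structure in stochastic gradient based sampling: improved analysis and faster algorithms. \emph{COLT}, 2023.

\bibitem{DP} J. Dedecker and C. Prieur. New dependence coefficients. Examples and applications to statistics. \emph{Probab. Theory Related Fields} 132, 2005.

\bibitem{DZ} A. Dembo and O. Zeitouni. \emph{Large Deviations Techniques and Applications}, 2nd ed. Springer, 1998.

\bibitem{GYH} W. Guo, B. Yuan, Y. He, J. Liang, M. Tao and Y. Chen. Subpolynomial-query proximal sampling beyond log-concavity. arXiv:2611.03442, 2026.

\bibitem{HS} D. Hsu and S. Sabato. Loss minimization and parameter estimation with heavy tails. \emph{J. Mach. Learn. Res.} 17, 2016.

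\bibitem{KM} Y.-H. Kim and E. Milman. A generalization of Caffarelli's contraction theorem via (reverse) heat flow. \emph{Math. Ann.} 354, 2012.

\bibitem{LST} Y. T. Lee, R. Shen and K. Tian. Structured logconcave sampling with a restricted Gaussian oracle. \emph{COLT}, 2021.

\bibitem{OAI} OpenAI. Subpolynomial query complexity for well-conditioned log-concave sampling. Preprint, github.com/openai/math, September 2026.

\bibitem{OW} W. Ou and X. Wang. Tight sampling complexity with stochastic gradient oracles in fixed dimensions. arXiv:2609.12590, 2026.

\bibitem{PW} D. Paulin and P. A. Whalley. Theoretical guarantees for stochastic gradient Langevin dynamics. arXiv:2610.01651, 2026.

\bibitem{Tropp} J. A. Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.

\bibitem{VZT} S. J. Vollmer, K. C. Zygalakis and Y. W. Teh. Exploration of the (non-)asymptotic bias and variance of stochastic gradient Langevin dynamics. \emph{J. Mach. Learn. Res.} 17, 2016.

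\bibitem{WT} M. Welling and Y. W. Teh. Bayesian learning via stochastic gradient Langevin dynamics. \emph{ICML}, 2011.

\bibitem{YWLK} X. Ye, Y. Wang, G. Lin and C. X. Kong. Nonconvex stochastic gradient sampling at second order accuracy via noise correction. arXiv:2612.02923, 2026.

\bibitem{ZS} H. Zhou and T. Suzuki. Towards the query complexity of sampling under strong log-concavity and log-Sobolev inequalities. arXiv:2611.05813, 2026.

\end{thebibliography}

\end{document}
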